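\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hek}{\mathbb{H}^{k}}
\newcommand{\Rk}{\mathbb{R}^{2k}}
\newcommand{\Sk}{\mathbb{S}^{2k-1}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Fav}{\operatorname{Fav}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
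\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Favard measure and intrinsic Lipschitz graphs]{Favard measure and big pieces of intrinsic Lipschitz graphs in the Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an Ahlfors regular set of codimension one in the Heisenberg group $\Hek$, $k\geq2$, has big pieces of intrinsic Lipschitz graphs if and only if, in every ball centered on it, it meets a fixed proportion of the horizontal lines through the ball. No flatness assumption is needed. In particular such sets satisfy the bilateral weak geometric lemma.
\end{abstract}

\maketitle

\section{Introduction}

The big pieces of intrinsic Lipschitz graphs (BPiLG) condition is one of the main quantitative notions of rectifiability in the Heisenberg groups $\Hek$. In this paper we show that for $k\geq 2$ it is characterized by the size of vertical projections alone.

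In Euclidean spaces, rectifiability is characterized through projections by the theorem of Besicovitch and Federer. G.~David and S.~Semmes~\cite{DS1} proved that an Ahlfors regular set has big pieces of Lipschitz graphs if it has big projections and satisfies the weak geometric lemma (WGL), which says that the set is close to a plane at most locations and scales. They asked whether the WGL can be dropped when there are many big projections. After a partial result in~\cite{MO}, T.~Orponen~\cite{O} proved this when the good directions fill a ball. For sets in the plane, D.~D\k{a}browski~\cite{D} proved it assuming only that the projections are big on average.

In the Heisenberg setting, the analog of the theorem of David and Semmes is due to V.~Chousionis, K.~F\"assler and T.~Orponen~\cite{CFO} for $k=1$, and to K.~F\"assler, T.~Orponen and S.~Rigot~\cite{FOR} in general, see also~\cite{CFZ} for a recent account. S.~Rigot~\cite{R} then showed that BPiLG implies the bilateral weak geometric lemma (BWGL). In this characterization of BPiLG the WGL is an assumption. Our main result removes it. We write $\pi_\theta$ for the vertical projection along the horizontal lines with direction $\theta\in\Sk$, and we define the Favard measure of $A\subset\Hek$ by
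\[
\Fav(A)=\int_{\Sk}\calH^{2k+1}(\pi_\theta(A))\,d\theta .
\]
This is the invariant measure of the set of horizontal lines that meet $A$.

\begin{theorem}\label{thm:main}
Let $k\geq2$ and let $E\subset\Hek$ be Ahlfors regular with dimension $2k+1$. The following are equivalent.
\begin{itemize}
\item[$(i)$] $E$ has big pieces of intrinsic Lipschitz graphs.
\item[$(ii)$] There is $\delta_0>0$ such that for all $p\in E$, $r>0$, one can find $\theta_0\in\Sk$ with $\calH^{2k+1}(\pi_\theta(E\cap B(p,r)))\geq\delta_0r^{2k+1}$ whenever $|\theta-\theta_0|\leq\delta_0$.
\item[$(iii)$] There is $\delta_0>0$ such that $\Fav(E\cap B(p,r))\geq\delta_0r^{2k+1}$ for all $p\in E$, $r>0$.
\end{itemize}
Each of these conditions implies the BWGL.
\end{theorem}

The substance of the theorem is that $(iii)$ implies the WGL, see Theorem~\ref{thm:wgl}. Two features of $\Hek$ obstruct the Euclidean arguments. The horizontal lines through a point cover only a null set. Moreover, the projections of the balls centered along a horizontal line are sheared with respect to each other, so the usual covering lemmas do not apply to them.

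The proof has two steps. In the first and main one, Proposition~\ref{prop:main}, we show that $E$ has few holes. We slice by horizontal $2$-planes, which are Euclidean. Along a typical line the projection of a slice is almost constant at most scales, so a hole has to be compensated by distant parts of the slice. We rotate the line and use analyticity to show that such a compensation is impossible if these parts lie in boundedly many dyadic ranges of distances, Lemma~\ref{lem:local}. The slices are not Ahlfors regular, and the number of ranges is controlled through a smoothing estimate, Lemma~\ref{lem:smoothing}, and an absorption argument. In the second step we use the absence of holes to turn each failure of the cone condition into multiple intersections with a positive measure of lines, and we count these intersections.

Slicing by $2$-planes is the idea of B.~White's proof of Federer's theorem~\cite{W}. Counting multiple intersections with lines comes from~\cite{FOR,O}. The smoothing estimate rests on the classical decay of twisted convolutions, as used for instance in~\cite{MS}, and the pigeonholing of scales in Lemma~\ref{lem:directions} is in the spirit of~\cite{T}. The proof needs $k\geq2$, and we make no claim about $\mathbb H^1$.

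Section~\ref{sect:prelim} contains conventions and the results that we quote. Section~\ref{sect:plane} is about measures in the plane, and Section~\ref{sect:slices} about slices. The two steps are carried out in Sections~\ref{sect:holes} and~\ref{sect:end}.

\section{Preliminaries}\label{sect:prelim}

\subsection{The group}
We fix $k\geq2$ and set $m=2k+1$. The group $\Hek$ is $\Rk\times\R$ with the law
\[
(v,t)\cdot(v',t')=(v+v',t+t'+\omega(v,v')/2),
\]
where $\omega$ is the standard symplectic form. We use the dilations $(v,t)\mapsto(rv,r^2t)$, the norm $\|(v,t)\|=(|v|^4+16t^2)^{1/4}$ and the distance $d(p,q)=\|q^{-1}\cdot p\|$. We write $v(p)\in\Rk$ for the first component of $p$, and we identify $v\in\Rk$ with $(v,0)$. The left-invariant vector field associated with $e\in\Rk$ is $X_e(p)=(e,\omega(v(p),e)/2)$.

For $\theta\in\Sk$ set $\LL_\theta=\R\theta$, $\V_\theta=\theta^\perp\times\R$ and $\theta^\omega=\{v:\omega(\theta,v)=0\}$. Cosets of the groups $\V_\theta$ are called vertical hyperplanes. A \emph{line} with direction $\theta$ is a coset $p\cdot\LL_\theta$. It meets $\V_\theta$ at a single point $\pi_\theta(p)$. Up to a constant factor, $\calH^m(\pi_\theta(A))$ is the left-invariant measure of the set of lines with direction $\theta$ that meet $A$. For a ball of radius $r$ it is a constant times $r^m$.

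A closed set $E$ is Ahlfors regular if $\calH^m(E\cap B(p,r))$ is comparable to $r^m$ for all $p\in E$, $r>0$. From now on $E$ is such a set and $\mu$ is the restriction of $\calH^m$ to $E$. All constants may depend on $k$ and on the regularity constant of $E$.

\subsection{Intrinsic Lipschitz graphs}
For $\lambda\in(0,1)$ set
\[
C_\lambda(\theta)=\{p:\lambda\|p\|<|\langle v(p),\theta\rangle|\}.
\]
An intrinsic $(\lambda,\theta)$-Lipschitz graph is a set $\Gamma$ with $\pi_\theta(\Gamma)=\V_\theta$ and $p^{-1}\cdot q\notin C_\lambda(\theta)$ for all $p,q\in\Gamma$. The set $E$ has BPiLG if there are $\lambda$ and $c>0$ such that for all $p\in E$, $r>0$, one has $\mu(\Gamma\cap B(p,r))\geq cr^m$ for some $\theta$ and some intrinsic $(\lambda,\theta)$-Lipschitz graph $\Gamma$.

Set $\beta_E(p,r)=r^{-1}\inf_V\sup_{q\in E\cap B(p,r)}\dist(q,V)$, where $V$ runs over the vertical hyperplanes. The set $E$ satisfies the WGL if for each $\epsilon>0$
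\[
\int_0^r\mu\{q\in B(p,r):\beta_E(q,s)>\epsilon\}\,\frac{ds}s\leq C(\epsilon)r^m\qquad\text{for all }p\in E,\ r>0.
\]
The BWGL is the same condition with $\sup_{q\in V\cap B(p,r)}\dist(q,E)$ added inside the infimum. We use the following known facts.

\begin{theorem}\label{thm:known}\leavevmode
\begin{itemize}
\item[$(a)$] If $p^{-1}\cdot q\notin C_\lambda(\theta)$ for all $p,q\in A$, then $A$ is contained in an intrinsic $(\lambda,\theta)$-Lipschitz graph \cite[Theorem~27]{NY}, \cite[Section~3.2]{R}.
\item[$(b)$] Intrinsic $(\lambda,\theta)$-Lipschitz graphs are Ahlfors regular and satisfy the BWGL, with constants depending only on $\lambda$ and $k$. Sets with BPiLG satisfy the BWGL \cite{R}.
\item[$(c)$] Assume that $E$ satisfies the WGL, and that there is $c>0$ such that for all $p\in E$, $r>0$, some $\theta$ satisfies $\calH^m(\pi_\theta(E\cap B(p,r)))\geq cr^m$. Then $E$ has BPiLG \cite[Section~6]{FOR}.
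\end{itemize}
\end{theorem}

\subsection{Cubes and trees}
We fix a system of dyadic cubes on $E$, see~\cite{C,DS2}. For each $r\in2^{\mathbb Z}$ the cubes $Q$ with side $r_Q=r$ form a Borel partition of $E$, and these partitions are nested. There are $c_0>0$, $C_0\geq100$ and points $p_Q\in Q$ such that $E\cap B(p_Q,c_0r_Q)\subset Q$, $\diam Q\leq C_0r_Q/10$, and
\begin{equation}\label{e:thin}
\mu\{p:\dist(p,Q)+\dist(p,E\setminus Q)\leq sr_Q\}\lesssim s^{c_0}\mu(Q),\qquad0<s\leq1.
\end{equation}
Set $B_Q=B(p_Q,C_0r_Q)$, so that $B_{Q'}\subset B_Q$ for each descendant $Q'$ of $Q$.

A \emph{tree} with top $R$ is a finite family $\calT\ni R$ of subcubes of $R$ such that the parent and the siblings of each $Q\in\calT\setminus\{R\}$ belong to $\calT$. Its minimal cubes, the \emph{leaves}, partition $R$. For $D\geq2$, a \emph{$D$-neighbor} of $Q$ is a cube $Q'$ with $r_Q/D\leq r_{Q'}\leq r_Q$ and $\dist(Q,Q')\leq Dr_Q$. Let $\partial_D\calT$ be the set of $Q\in\calT$ that have a $D$-neighbor outside $\calT$. It contains the leaves, and
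\begin{equation}\label{e:boundary}
\sum_{Q\in\partial_D\calT}\mu(Q)\leq C(D)\mu(R).
\end{equation}
Indeed, such a cube $Q$ lies within distance $Dr_Q$ of $E\setminus R$, or of a leaf with side in $[r_Q/D,r_Q]$, or of a larger leaf disjoint from $Q$. In the second case each leaf accounts for boundedly many $Q$. The other two cases are summed using~\eqref{e:thin}.

\section{Two lemmas on measures in the plane}\label{sect:plane}

Let $\nu$ be a finite positive measure on $\R^2$, with coordinates $(b,s)$. A slope $\sigma\in[-1,1]$ is \emph{$H$-light} if $\nu\{|b-\sigma s|\leq w\}\leq Hw$ for all $w\geq1$. In this case
\begin{equation}\label{e:tails}
\int_{|b-\sigma s|\geq w}(1+|b-\sigma s|)^{-2}\,d\nu\lesssim\frac H{1+w},\qquad w\geq0.
\end{equation}
A \emph{test function} is a real Schwartz function $\psi$ on $\R$ whose Fourier transform has compact support in $\R\setminus\{0\}$. It is entire, it satisfies $|\psi(x+iy)|\leq Ce^{C|y|}(1+|x|)^{-2}$, and it is the derivative of another test function. Set
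\begin{gather*}
a_\psi(\sigma,S)=\int_{|s|<S}\psi(b-\sigma s)\,d\nu,\qquad a_\psi(\sigma)=a_\psi(\sigma,\infty),\\
J_w(\sigma)=\left\{j\in\mathbb Z:\nu\{|b-\sigma s|\leq w,\ 2^j\leq|s|<2^{j+1}\}>0\right\}.
\end{gather*}

The first lemma says that parts of $\nu$ lying at very different distances from the origin cannot cancel each other for many slopes.

\begin{lemma}\label{lem:local}
Let $H,N\geq1$, $\eta>0$, and let $\calF$ be a finite family of test functions. There are $\tau>0$ and $L$ such that the following holds for every large enough power of two $A$. Let $G$ be a measurable set of $H$-light slopes. Assume that for each $\sigma\in G$ at most $N$ elements $j\in J_A(\sigma)$ satisfy $2^j\geq A$, and that $|a_\psi(\sigma)|\leq\tau$ for all $\psi\in\calF$. Then for each $\sigma\in G$ outside a set of measure $\eta$, all but $L$ of the integers $j$ with $2^j\geq A$ satisfy
\begin{equation}\label{e:local}
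J_{A/2}(\sigma)\cap[j-3,j+3]=\emptyset\qquad\text{and}\qquad\max_{\psi\in\calF}|a_\psi(\sigma,2^j)|\leq\eta .
\end{equation}
\end{lemma}

\begin{proof}
Write $A=2^{j_*}$. For $\sigma\in G$ choose an integer $w\in[A/2,A/2+N]$ such that $J_w(\sigma)$ and $J_{w+1}(\sigma)$ have the same elements in $[j_*,\infty)$. Let $J(\sigma)$ consist of these elements and $j_*$. If $\sigma$ and $\sigma'$ have the same $w$, then
\begin{equation}\label{e:agree}
J(\sigma)\cap[j_*,j]=J(\sigma')\cap[j_*,j]\qquad\text{whenever }2^{j+1}|\sigma-\sigma'|\leq1.
\end{equation}
Let $1=n_0<n_1<\dots<n_{N+1}$ be integers to be chosen. For some $i\leq N$, no difference of consecutive elements of $J(\sigma)$ lies in $(n_i,n_{i+1}]$. Cut $J(\sigma)$ into \emph{blocks} at the differences larger than $n_{i+1}$, and number the blocks $0,1,\dots$ starting from the highest one. Split $G$ into at most $(N+1)^3$ classes according to $w$, $i$ and the number of blocks.

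Fix a class $G_0$ and set $D=2^{(N+1)n_i+1}$. Suppose that the block number $q$ of $\sigma\in G_0$ has smallest element $j$. Its largest element is at most $j+Nn_i$. By~\eqref{e:agree}, every $\sigma'\in G_0$ with $|\sigma-\sigma'|\leq2^{-j}/D$ has the same blocks number $q,q+1,\dots$ as $\sigma$. Define inductively
\[
G_{q+1}=\{\sigma\in G_q:|G_q\cap[\sigma-h,\sigma+h]|\geq\gamma h\text{ for all }0<h\leq1\}.
\]
The Vitali covering lemma gives $|G_q\setminus G_{q+1}|\lesssim\gamma$. We fix $\gamma=\gamma(\eta,N)$ so that the sets $G_0\setminus G_N$ of all the classes have total measure at most $\eta$.

Fix $\psi\in\calF$ and let $a_q(\sigma)=a_\psi(\sigma,2^{e+1})$, where $e$ is the largest element of the block number $q$. We claim that $|a_q|\leq\tau_q$ on $G_q$ whenever this block exists, for suitable $\tau_0<\dots<\tau_N=\eta/2$ that depend on $n_i$ but not on $n_{i+1}$ or $A$. For $q=0$ this follows from~\eqref{e:tails} if $\tau$ and $1/A$ are small compared with $\tau_0$.

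Assume the claim for $q$ and let $\sigma\in G_{q+1}$. Let $j$ and $e$ be the smallest and largest elements of its block number $q$, and set
\[
\Phi(h)=\int_{2^j\leq|s|<2^{e+1}}\psi(b-\sigma s-2^{-j}hs)\,d\nu .
\]
In this integral $1\leq2^{-j}|s|\leq D$. Hence $\Phi$ is entire and $|\Phi(h)|\leq CHe^{CD|h|}$. If $\varphi$ is a fixed smooth function with integral one supported in $[-1,1]$, three integrations by parts in $h$ and~\eqref{e:tails} give
\begin{equation}\label{e:mean}
\left|\int\Phi(Th)\varphi(h)\,dh\right|\leq CT^{-3}(DT)^2H\leq\tau_{q+1}/2
\end{equation}
for a suitable $T=T(D,H,\calF,\tau_{q+1})$. If $|h|\leq1/D$ and $\sigma'=\sigma+2^{-j}h\in G_q$, then $\sigma'$ has the same blocks number $q$ and $q+1$ as $\sigma$, so~\eqref{e:tails} gives
\[
a_q(\sigma')=\Phi(h)+a_{q+1}(\sigma)+O(H/A+H2^{-n_{i+1}}).
\]
We will take the error smaller than $\tau_0$. The entire function $\Phi+a_{q+1}(\sigma)$ is then at most $2\tau_q$ in absolute value on a subset of $[-1,1]$ of measure at least $\gamma/D$. It belongs to a normal family that depends only on $D$, $H$ and $\calF$. Since a nonzero entire function has isolated zeros, it is at most $\tau_{q+1}/2$ in absolute value on $[-T,T]$ if $\tau_q$ is small enough. With~\eqref{e:mean} we get $|a_{q+1}(\sigma)|\leq\tau_{q+1}$.

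Thus, given $n_i$, we choose $\tau_{N-1},\dots,\tau_0$ and then $n_{i+1}$. After doing so for $i=0,\dots,N$ we choose $\tau$ and a lower bound for $A$. This proves the claim.

Finally let $\sigma\in G_N$, and let $j\geq j_*$ be at distance more than $3$ from the convex hull of each block. Then $a_\psi(\sigma,2^j)=a_q(\sigma)+O(H/A)$ for some $q$, and~\eqref{e:local} holds. We may take $L=(N+1)(Nn_N+7)$.
\end{proof}

The second lemma says that a measure whose projections are almost constant has no edge.

\begin{lemma}\label{lem:edge}
Given $c,H,W>0$, there are $\epsilon>0$ and a finite family $\calF$ of test functions such that no finite measure $\nu$ has the three following properties:
\begin{itemize}
\item[$(i)$] $\nu([-W,W]^2)\geq c$,
\item[$(ii)$] $\nu(\{b>W\}\cap[-1/\epsilon,1/\epsilon]^2)=0$,
\item[$(iii)$] every $\sigma\in[-1,1]$ outside a set of measure $\epsilon$ is $H$-light and satisfies $|a_\psi(\sigma)|\leq\epsilon$ for all $\psi\in\calF$.
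\end{itemize}
\end{lemma}

\begin{proof}
Let $\psi$ be a test function and $\varphi\in C_c^\infty(-1,1)$. We first show that if both endpoints $\sigma_1,\sigma_2$ of an interval $I$ are $H$-light, then
\begin{equation}\label{e:gap}
\left|\int_I\varphi\,a_\psi\right|\leq C(\varphi,\psi)H|I|.
\end{equation}
If $|s||I|\leq1$, the integral $\int_I\varphi(\sigma)\psi(b-\sigma s)\,d\sigma$ is $O(|I|(1+|b-\sigma_1s|)^{-2})$. If $|s||I|>1$ we integrate by parts. The boundary terms are $O(|I|(1+|b-\sigma_is|)^{-2})$, $i=1,2$. All these terms are handled by~\eqref{e:tails}. The remainder is $O(s^{-2}(1+\dist(b,sI))^{-2})$. Its $\nu$-integral over $S\leq|s|<2S$ is $O(H|I|/S)$, and summing over dyadic $S\gtrsim1/|I|$ gives~\eqref{e:gap}.

Suppose that the lemma fails. Take counterexamples $\nu_n$ with $\epsilon=1/n$ and with $\calF$ made of the first $n$ terms of a dense sequence of test functions. Lightness gives $\nu_n([-w,w]^2)\leq2Hw$ for $w\geq1$. So a subsequence converges, as tempered distributions, to a nonzero positive measure $\nu$ supported in $\{b\leq W\}$.

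The function $\Psi(b,s)=\int\varphi(\sigma)\psi(b-\sigma s)\,d\sigma$ is Schwartz, because its Fourier transform at $(x,y)$ is a multiple of $\widehat\psi(x)\varphi(-y/x)/|x|$. The slopes with the properties in $(iii)$ form a closed set. Applying~\eqref{e:gap} to its complementary intervals, we get $\int\Psi\,d\nu=\lim\int\Psi\,d\nu_n=0$ for $\psi$ in our dense sequence. It follows that $\widehat\nu$ vanishes on $\{|y|<|x|\}$.

Now convolve $\nu$ in the variable $s$ with a nonzero nonnegative Schwartz function with compact spectrum. The result is nonzero and has compact spectrum, so it is real analytic. It also vanishes on $\{b>W\}$, which is a contradiction.
\end{proof}

\section{Slices}\label{sect:slices}

\subsection{Marked lines}
Let $\calP$ be the set of $2$-dimensional subspaces of $\Rk$ on which $\omega$ vanishes. Each $P\in\calP$ is a subgroup of $\Hek$. Its cosets $\Pi=p\cdot P$, which we call \emph{slices}, are isometric to the Euclidean plane through $z\mapsto p\cdot z$. A \emph{flag} is a pair $(\theta,P)$ where $\theta\in P$ is a unit vector taken up to sign. The unitary group acts transitively on $\calP$ and on the set of flags, and we give both sets their invariant probability measures. The measure of a set $\Theta$ of flags is denoted by $|\Theta|$.

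A \emph{marked line} with flag $(\theta,P)$ is a line $l$ with direction $\theta$ together with the plane $P$. It lies in the slice $l\cdot P$. We normalize the invariant measures on the spaces of cosets of $\LL_\theta$ and of $P$ so that Fubini's formula holds with the Lebesgue measure of $\Hek$. Integrating over flags gives a measure $\Lambda$ on marked lines. The cosets of $P$ that meet a ball of radius $r$ have measure a constant times $r^{m-1}$.

Let $u\geq0$ be continuous and compactly supported on $\Hek$. Let $l$ be a marked line with slice $\Pi$, and let $b$ be the signed distance to $l$ in $\Pi$. We say that $l$ is \emph{$H$-light for $u$} if $\int_{\Pi\cap\{|b|\leq w\}}u\leq Hw$ for all $w>0$. For a test function $\psi$ set
\[
a^*_\psi(l,r)=\sup_{r/2\leq|r'|\leq r}\ \frac1r\left|\int_\Pi\psi(b/r')\,u\right|.
\]

\begin{lemma}\label{lem:square}
The marked lines that are not $H$-light for $u$ have measure $\lesssim\|u\|_1/H$. Moreover
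\[
\sum_{r\in2^{\mathbb Z}}\int_{\{l\ H\text{-light}\}}a^*_\psi(l,r)^2\,d\Lambda(l)\leq C(\psi)H\|u\|_1 .
\]
\end{lemma}

\begin{proof}
Fix a flag and a slice. The integrals of $u$ over the corresponding parallel lines define a function $f\in L^1(\R)$. The first claim is the weak type estimate for its maximal function. For the second one take the Calder\'on--Zygmund decomposition $f=g+\sum f_I$ at height $10H$. Light points lie outside the intervals $2I$. The contribution of $g$ to $a_\psi^*$ has square sum $\lesssim\|g\|_2^2\lesssim H\|f\|_1$, by Plancherel's theorem and the Sobolev inequality in $r'$. The contribution of $f_I$, summed over $r$ and integrated outside $2I$, is $\lesssim\|f_I\|_1$. Since $a^*_\psi\lesssim H$ at light points, we get the bound $CH\|f\|_1$. It remains to integrate over slices and flags.
\end{proof}

\subsection{Smoothing}
Fix a smooth function $\phi\geq0$ supported in $B(0,3C_0)$ and positive on the closure of $B(0,2C_0)$. For a cube $Q$, let $\phi_Q$ be obtained by dilating $\phi$ by $r_Q$, translating it by $p_Q$, and normalizing its integral to be $\mu(Q)$. Then
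\begin{equation}\label{e:bump}
\int_l\phi_Q\gtrsim1\qquad\text{for every line $l$ that meets }B_Q.
\end{equation}
We fix a small dyadic number $r_*$, on which no constant will depend, and we only consider cubes with side at least $r_*$. If $U$ is a finite union of such cubes, $u_U$ denotes the sum of the $\phi_{Q'}$ over the cubes $Q'\subset U$ with side $r_*$. The next lemma says that most slices do not see how the mass is distributed at small scales.

\begin{lemma}\label{lem:smoothing}
If $\calA$ is a finite family of disjoint cubes with side at most $1$, then
\[
\int_{\calP}\int_{\Hek/P}\Big\|\sum_{Q\in\calA}(u_Q-\phi_Q)\Big\|^2_{H^{-2}(\Pi)}\,d\Pi\,dP\lesssim\sum_{Q\in\calA}r_Q^{1/4}\mu(Q).
\]
\end{lemma}

\begin{proof}
For a function $h$ on $\Hek$ let $[h]^2=\iint\|h\|_{H^{-2}(\Pi)}^2\,d\Pi\,dP$. For a kernel $K$ on $\Rk$ let
\[
B_K(h,h')=\int_{\Hek}\int_{\Rk}h(p)\,h'(p\cdot z)\,K(z)\,dz\,dp .
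\]
Then $[h]^2=B_K(h,h)$ with $K(z)=c|z|^{2-2k}G(|z|)$, where $G$ is the kernel of $(1-\Delta)^{-2}$ in $\R^2$. We write $K(z)=\sum_{r\in2^{\mathbb Z}}(1+r)^{-1}r^{2-2k}K_r(z/r)$, where the $K_r$ form a bounded subset of $C_c^\infty(\Rk)$.

Let $K'\in C_c^\infty(\Rk)$. After a Fourier transform in $t$, the form $B_{K'}$ is given at frequency $\tau$ by the operator on $L^2(\Rk)$ with kernel $K'(v'-v)e^{i\tau\omega(v,v')/2}$. Its norm is $\lesssim\min(1,|\tau|^{-k})$, as one sees by writing $K'$ as a Fourier integral and using Plancherel's theorem. Next,
\[
(X_eg)(p\cdot z)=\langle e,\nabla_z\rangle[g(p\cdot z)]+\tfrac12\omega(z,e)\,\partial_tg(p\cdot z).
\]
So a horizontal derivative in either argument of $B_{K'}$ can be moved to the kernel, at the cost of a factor $1+|\tau|$. Since $k\geq2$, we get $|B_{K'}(X_eg,X_{e'}g')|\lesssim\|g\|_2\|g'\|_2$ for unit vectors $e,e'$. By scaling, if $h=\sum_iX_{e_i}g_i$ for an orthonormal basis $(e_i)$, then
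\begin{equation}\label{e:form}
[h]^2\lesssim\sum_{r\in2^{\mathbb Z}}(1+r)^{-1}\min\Big(r^2\|h\|_2^2,\sum_i\|g_i\|_2^2\Big).
\end{equation}

Let $Q'$ be a cube with side $\rho$, and let $h_{Q'}$ be the sum of the $\phi_{Q''}$ over its children, minus $\phi_{Q'}$. This function is $O(1/\rho)$, has mean zero, and is smooth at scale $\rho$. A mean zero function in $C_c^\infty$ is the Euclidean divergence of a field in $C_c^\infty$, hence also a horizontal divergence because $\partial_t$ is a commutator. Thus $h_{Q'}=\sum X_{e_i}g_i$, where the $g_i$ are $O(1)$ and supported in $B(p_{Q'},C\rho)$.

Let $h_\rho$ be the sum of the $h_{Q'}$ over the subcubes with side $\rho$ of the cubes of $\calA$. Their total measure is $\mu_\rho=\sum_{Q\in\calA,\,r_Q\geq\rho}\mu(Q)$. By~\eqref{e:form}, $[h_\rho]^2\lesssim\log(2/\rho)\,\rho\mu_\rho\lesssim\rho^{1/2}\mu_\rho$. The function in the statement is $\sum_{\rho>r_*}h_\rho$, and
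\[
\Big(\sum_\rho[h_\rho]\Big)^2\lesssim\sum_\rho\rho^{1/4}\mu_\rho\lesssim\sum_{Q\in\calA}r_Q^{1/4}\mu(Q).\qedhere
\]
\end{proof}

\section{Sets with large Favard measure have few holes}\label{sect:holes}

\subsection{Exposed cubes}

\begin{definition}
Given $A_0\geq C_0$ and $\xi\in\Sk$, a cube $Q$ is \emph{$(A_0,\xi)$-exposed} if $\langle\xi,v(p)-v(p_Q)\rangle\leq C_0r_Q$ for all $p\in E\cap B(p_Q,A_0r_Q)$.
\end{definition}

\begin{lemma}\label{lem:full}
Given $\kappa>0$ and $A_0$, there are $K_0$ and $D$ with the following property. Let $\theta\in\Sk$, and assume that no $D$-neighbor of $Q$ is $(A_0,\xi)$-exposed with $|\langle\xi,\theta\rangle|\leq\kappa$. Then every line with direction $\theta$ that meets $2B_Q$ meets $B_{Q'}$ for some cube $Q'$ with $r_{Q'}=r_Q/2$ and $\dist(Q,Q')\leq K_0r_Q$.
\end{lemma}

\begin{proof}
We use the viability theorem \cite[Chapter~4, Theorem~2.4]{CLSW}. Let $F$ be a closed subset of a Euclidean space. A proximal normal at $x\in F$ is a vector $n$ such that, for some $C$, $\langle n,y-x\rangle\leq C|y-x|^2$ for all $y\in F$. Let $\Phi$ be a continuous set-valued map with nonempty compact convex values and linear growth. If $\min_{w\in\Phi(x)}\langle n,w\rangle\leq0$ for all such $x$ and $n$, then each point of $F$ is the origin of a solution of $x'\in\Phi(x)$ that stays in $F$.

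Let $K_0=K_0(\kappa)$ be large, and suppose that the lemma fails for a sequence $D\to\infty$. Normalize so that $p_Q=0$ and $r_Q=1$. Along a subsequence the sets converge locally in Hausdorff distance to a closed set $F\ni0$, and the lines converge to a line $q\cdot\LL_\theta$ with $\|q\|\leq2C_0$. It suffices to show that this line meets $F\cap B(0,K_0/2)$.

Let $n$ be a proximal normal at $x\in F$, and define $\xi\in\Rk$ by $\langle\xi,e\rangle=\langle n,X_e(x)\rangle$. Then $\langle\xi,v(y)-v(x)\rangle\leq Cd(x,y)^2$ for $y\in F$ near $x$. If $\xi\neq0$, it follows that for a small fixed $\rho$, and far enough in the sequence, a cube with side $\rho$ close to $x$ is $(A_0,\xi/|\xi|)$-exposed. Therefore $|\langle\xi,\theta\rangle|\geq\kappa|\xi|$. For each $e\in\Rk$ the viability theorem thus applies to $\Phi(x)=\{X_{e+s\theta}(x):|s|\leq|e|/\kappa\}$. We call following a solution in $F$ for a unit time an $e$-move.

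An $e$-move increases $\omega(\theta,v(\cdot))$ by exactly $\omega(\theta,e)$. So one move of bounded length leads from $0$ to a point $x\in F$ with $x^{-1}\cdot q\in\theta^\omega\times\R$. Since $k\geq2$, the form $\omega$ does not vanish on $\theta^\omega$. Hence $x^{-1}\cdot q=e_1\cdots e_5$ with bounded $e_i\in\theta^\omega$, the last four factors forming a commutator. The group $\LL_\theta$ commutes with $\theta^\omega\times\R$, so an $e_i$-move is a right multiplication by an element of $e_i\cdot\LL_\theta$. These five moves lead from $x$ to a point of $F\cap(q\cdot\LL_\theta)$ whose norm is bounded in terms of $\kappa$.
\end{proof}

\subsection{Choosing directions}
Condition $(iii)$ of Theorem~\ref{thm:main} provides only a measurable set of good flags. The next lemma finds arcs in which such a set is spread almost everywhere. For each $P\in\calP$ we divide the circle of flags $(\theta,P)$ into nested families of $2^j$ equal arcs, the arcs of generation $j$, measurably in $P$. We write $\xi_P$ for the orthogonal projection of $\xi$ on a subspace $P$.

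\begin{lemma}\label{lem:directions}
Let $\delta>0$ and let $\epsilon(\cdot)$ and $\Phi(\cdot)$ be positive functions. There is a finite set of dyadic numbers in $(0,1)$ with the following property. For every set $\Theta$ of flags with $|\Theta|\geq\delta$, there are $\kappa$ in this set, an integer $j\geq\Phi(\kappa)$ and $f,f'\in\Sk$ such that, whenever $\xi\in\Sk$ satisfies
\begin{equation}\label{e:xi}
\min(|\langle\xi,f\rangle|,|\langle\xi,f'\rangle|)\leq2\kappa,
\end{equation}
there are dyadic numbers $\zeta,\alpha\in[\kappa,1/2]$ and a set $\calP_\xi\subset\calP$ of measure at least $c(\kappa)>0$ whose elements $P$ satisfy:
\begin{itemize}
\item[$(i)$] $P$ contains a unit vector within distance $\kappa$ of $f$ or $f'$, and $|\xi_P|\geq\zeta$,
\item[$(ii)$] if $I_P$ is the arc of radius $\alpha$ centered at the direction of $P\cap\xi^\perp$, then the arcs of generation $j$ in which $\Theta$ has density at least $\delta/2$ cover all of $I_P$ but a proportion $\epsilon(\zeta)$.
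\end{itemize}
\end{lemma}

\begin{proof}
Let $\Theta_j$ be the union of the arcs of generation $j$ such that $\Theta$ has density at least $\delta/2$ in the arc and in all its ancestors. These sets decrease and $|\Theta_j|\geq\delta/2$. Let $\gamma$ be a small dyadic number depending on $\delta$. Given integers $j_1\leq j_0$, set
\[
\alpha_i=\gamma2^{-j_i},\qquad\zeta_1=\gamma^2/4,\qquad\zeta_0=\gamma^6\alpha_1,\qquad\kappa=\gamma\zeta_0\alpha_0,
\]
and $j=\max(j_0,\lceil\Phi(\kappa)\rceil)$. Since the sequence $|\Theta_j|$ converges, we can choose $j_1$ and then $j_0$ so that
\[
|\Theta_{j_i}|-|\Theta_j|<\gamma^3\epsilon(\zeta_i),\qquad i=0,1.
\]
For fixed $(j_1,j_0)$ this is an open condition on the compact space of nonincreasing sequences in $[0,1]$. So finitely many pairs $(j_1,j_0)$ suffice for all $\Theta$.

Let $\Theta'$ be the set of flags in $\Theta_j$ such that, for $i=0,1$, the arc $I$ of generation $j_i$ containing the flag contains the arc of radius $2\alpha_i$ around it, and $I\setminus\Theta_j$ has density at most $\gamma^2\epsilon(\zeta_i)$ in $I$. Call a flag \emph{good} if $\Theta'$ has density at least $\gamma$ in the ball of radius $\kappa$ around it. We have $|\Theta_j\setminus\Theta'|\lesssim\gamma$, and the flags of $\Theta'$ that are not good have measure $\lesssim\gamma$. So the good flags have measure at least $\delta/4$.

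The directions $\theta$ such that $(\theta,P)$ is good for a proportion at least $\delta/8$ of the planes $P\ni\theta$ have measure at least $\delta/8$. By Fubini's theorem some plane of $\calP$ contains two such directions $f,f'$ whose angle has sine at least $\gamma$. In particular $f'\in f^\omega$. The planes of $\calP$ through $f$ correspond to the directions in $f^\omega\cap f^\perp$. Hence, if $\gamma$ is small, for every $\xi$ there is a good flag $(f,P)$ with $|\xi_P|\geq\gamma|\xi_{f^\omega}|$. The same holds for $f'$.

Assume for instance that $|\langle\xi,f\rangle|\leq2\kappa$. If $|\xi_{f^\omega}|\geq\gamma^4\alpha_1$, set $i=0$ and take a good flag $(f,P)$ with $|\xi_P|\geq\gamma^5\alpha_1$. Otherwise $|\langle\xi,f'\rangle|\leq\gamma^4\alpha_1$, and $\xi$ is almost normal to $f^\omega$, so that $|\xi_{(f')^\omega}|\geq\gamma/2$. In this case set $i=1$ and take a good flag $(f',P)$ with $|\xi_P|\geq\gamma^2/2$.

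In both cases, each flag $(\theta,P')\in\Theta'$ within distance $\kappa$ of the chosen one satisfies $|\xi_{P'}|\geq\zeta_i$, and the angle between $\theta$ and $P'\cap\xi^\perp$ is at most $\alpha_i$. We let $\calP_\xi$ be the set of these planes $P'$, and we take $\zeta=\zeta_i$, $\alpha=\alpha_i$.
\end{proof}

\subsection{Stable trees}
From now on $E$ satisfies condition $(iii)$ of Theorem~\ref{thm:main}, and constants may depend on $\delta_0$. Let $\calL(Q)$ be the set of marked lines that meet $Q$ and are $H$-light for $u_Q$. Let $F_Q(\theta,P)$ be the measure of the set of lines of $\calL(Q)$ with flag $(\theta,P)$, divided by $\mu(Q)$. Then $0\leq F_Q\lesssim1$. By Lemma~\ref{lem:square} we can fix $H\geq1$ and $\delta>0$ so that
\begin{equation}\label{e:delta}
|\{F_Q\geq\delta\}|\geq\delta\qquad\text{for every cube }Q.
\end{equation}
If $Q$ is partitioned into cubes $Q'$, then $u_{Q'}\leq u_Q$, and hence
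\begin{equation}\label{e:sub}
\calL(Q)\subset\bigcup\calL(Q'),\qquad\mu(Q)F_Q\leq\sum\mu(Q')F_{Q'}.
\end{equation}
A tree with top $R$ is \emph{$\epsilon_*$-stable} if $\|F_Q-F_R\|_2\leq\epsilon_*$ for all its cubes $Q$.

\begin{lemma}\label{lem:trees}
The subcubes of a cube $R_0$ with side at least $r_*$ can be partitioned into $\epsilon_*$-stable trees whose tops have total measure $\lesssim\epsilon_*^{-2}\mu(R_0)$.
\end{lemma}

\begin{proof}
Starting from a top $R$, go down and declare a cube to be a leaf when it has side $r_*$, or has a child $Q$ with $\|F_Q-F_R\|_2>\epsilon_*$. In the second case its children become new tops. The new tops and the leaves with side $r_*$ form a partition $\calA$ of $R$. By~\eqref{e:sub} and $F_R\geq0$,
\[
\sum_{Q\in\calA}\mu(Q)\|F_Q-F_R\|_2^2\leq\sum_{Q\in\calA}\mu(Q)\|F_Q\|_2^2-\mu(R)\|F_R\|_2^2.
\]
The left-hand side is $\gtrsim\epsilon_*^2$ times the measure of the new tops. The sum of the right-hand sides over all trees telescopes and is $\lesssim\mu(R_0)$.
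\end{proof}

\subsection{The main estimate}

\begin{proposition}\label{prop:main}
There are $\epsilon_*>0$, $K$ and $C$ with the following property. For every $\epsilon_*$-stable tree $\calT$ with top $R$, there are $f\in\Sk$ and $\calO\subset\calT$ with $\sum_{O\in\calO}\mu(O)\leq C\mu(R)$ such that, for each $Q\in\calT$, every line with direction $f$ that meets $B_Q$ meets a ball $B_O\subset B(p_Q,Kr_Q)$ with $O\in\calO$.
\end{proposition}

The proof occupies the rest of this section.

\subsubsection*{Constants}
Let $c>0$ be a small constant, depending only on $k$, $\delta$ and the regularity of $E$, to be fixed in Step~4. For each dyadic $\zeta\leq1$ apply Lemma~\ref{lem:edge} with $c/2$, $3H$ and $W=10C_0/\zeta$, and call the result $\epsilon_\zeta\leq1$ and $\calF_\zeta$. By~\eqref{e:delta} we may apply Lemma~\ref{lem:directions} to $\Theta=\{F_R\geq\delta\}$, with $\epsilon(\zeta)=\epsilon_\zeta/100$ and a function $\Phi$ to be fixed in Step~4. We get $\kappa$, $j$, $f$ and $f'$. Set
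\[
\epsilon=\min_{\zeta\geq\kappa}\epsilon_\zeta,\qquad\calF=\bigcup_{\zeta\geq\kappa}\calF_\zeta,\qquad A_0=\frac{10C_0}{\epsilon\kappa}.
\]
Let $K_0$ and $D$ be given by Lemma~\ref{lem:full}. Set $K=4(K_0+C_0)$, and enlarge $D$ so that it is large compared with $K$. We will then choose
\[
\eta,\quad N,\quad(\tau,L,A),\quad\rho,\quad\rho',\quad D',\quad\Phi(\kappa),\quad\epsilon_*
\]
in this order. Each depends only on $\kappa$ and on the previous ones, and not on $j$. Since $\kappa$ takes finitely many values, the final constants are uniform. Unless otherwise stated, implicit constants may depend on $\kappa$ but not on the constants in this list.

Call a cube \emph{exposed} if it is $(A_0,\xi)$-exposed for some $\xi$ satisfying~\eqref{e:xi}. Set
\[
M=\max_{R'\in\calT}\ \frac1{\mu(R')}\sum_{\substack{Q\in\calT,\ Q\subseteq R'\\Q\text{ exposed}}}\mu(Q).
\]
Our goal is to bound $M$. Fix $R'\in\calT$, let $\calT'$ be the tree of the cubes of $\calT$ below $R'$, including $R'$, and set $u=u_{R'}$.

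\subsubsection*{Step 1: obstacles}
Call $Q\in\calT'$ an \emph{obstacle} if it belongs to $\partial_D\calT'$ or has an exposed $D$-neighbor. By~\eqref{e:boundary},
\begin{equation}\label{e:obstacles}
\sum_{O\text{ obstacle}}\mu(O)\lesssim(1+M)\mu(R').
\end{equation}
Let $\theta$ be within distance $\kappa$ of $f$ or $f'$, and let $Q\in\calT'$ not be an obstacle. We can apply Lemma~\ref{lem:full} repeatedly, staying in $\calT'$, until we reach an obstacle. Therefore
\begin{equation}\label{e:hit}
\parbox{0.8\textwidth}{every line with direction $\theta$ that meets $2B_Q$ meets $B_O$ for some obstacle $O$ with $r_O\leq r_Q$ and $B_O\subset B(p_Q,Kr_Q)$.}
\end{equation}
Once $M$ is bounded, the proposition follows by taking $R'=R$ and letting $\calO$ be the set of obstacles.

\subsubsection*{Step 2: few slices graze a cube}
Let $\calP_0$ be the set of $P\in\calP$ that contain a unit vector within distance $\kappa$ of $f$ or $f'$. A marked line with plane in $\calP_0$ and slice $\Pi$ \emph{grazes} $Q\in\calT'$ if it meets $B_Q$ and
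\[
\int_{\Pi\cap B(p_Q,3Kr_Q)}u\leq c_1r_Q.
\]
We claim that, for a suitable $c_1>0$,
\begin{equation}\label{e:graze}
\sum_{Q\in\calT'}\Lambda\{l:l\text{ grazes }Q\}\lesssim(1+M)\mu(R').
\end{equation}
The terms where $Q$ is an obstacle are covered by~\eqref{e:obstacles}. Let $Q$ be another cube, and normalize $r_Q=1$. The cubes with side $1$ that meet $B(p_Q,K)$ belong to $\calT'$. Their union $U$ is partitioned by the family $\calA$ of the maximal obstacles with side at most $1$ that it contains, because leaves are obstacles. Set $\tilde u=\sum_{O\in\calA}\phi_O$.

Let $P\in\calP_0$ and let $\Pi$ be a coset of $P$ that meets $B_Q$. Then $\Pi$ contains a strip of width $1$ made of lines to which~\eqref{e:hit} applies. Each of them meets $B_O$ for some $O\in\calA$, so~\eqref{e:bump} gives $\int_\Pi\tilde u\gtrsim1$. Both $\tilde u$ and $u_U\leq u$ are supported in $B(p_Q,3K)$. If $c_1$ is small, the slice of a grazing line therefore satisfies $\|u_U-\tilde u\|_{H^{-2}(\Pi)}\gtrsim1$. By Lemma~\ref{lem:smoothing}, after undoing the normalization,
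\[
\Lambda\{l:l\text{ grazes }Q\}\lesssim\sum_{O\in\calA}(r_O/r_Q)^{1/4}\mu(O).
\]
Each obstacle appears for boundedly many cubes $Q$ of each side $r_Q\geq r_O$. So~\eqref{e:graze} follows from~\eqref{e:obstacles}.

\subsubsection*{Step 3: discarding lines and cubes}
Let $n(l)$ be the number of leaves $Q'$ of $\calT'$ with $l\in\calL(Q')$. By~\eqref{e:sub} and stability, the function $n-\chi_{\calL(R')}$ is nonnegative and has integral at most $2\epsilon_*\mu(R')$. Let $X$ be the set of marked lines $l$ such that $l\notin\calL(R')$, or $n(l)\geq2$, or $l$ meets $B_{Q'}$ for more than $N$ leaves $Q'$. Then
\begin{equation}\label{e:X}
\sum_{Q'\text{ leaf}}\Lambda(\calL(Q')\cap X)=\int_Xn\,d\Lambda\lesssim(\epsilon_*+N^{-1})\mu(R').
\end{equation}
A marked line outside $X$ is $H$-light for $u$. By~\eqref{e:sub} it cannot belong to $\calL(Q)$ for two disjoint cubes $Q\in\calT'$.

Call $Q\in\calT'$ \emph{spoiled} if more than $N$ of its ancestors belong to $\partial_D\calT'$, or if
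\[
\sum_{Q'\subseteq Q,\ Q'\text{ leaf}}\Lambda(\calL(Q')\cap X)>\eta\mu(Q).
\]
By~\eqref{e:boundary} and~\eqref{e:X}, if $N$ is large and $\epsilon_*\leq\eta$ is small in terms of $\eta$, the maximal spoiled cubes have total measure at most $\mu(R')/4$. Hence
\begin{equation}\label{e:spoiled}
\sum_{Q\text{ exposed and spoiled}}\mu(Q)\leq M\mu(R')/4.
\end{equation}

For dyadic $r$, let $Y_r$ be the set of marked lines that graze more than $N$ cubes with side $Ar$, or that are $H$-light for $u$ and satisfy $a^*_\psi(l,r)>\tau$ for some $\psi\in\calF$. By~\eqref{e:graze} and Lemma~\ref{lem:square},
\begin{equation}\label{e:Y}
\sum_r\Lambda(Y_r)\lesssim\left(\frac{1+M}N+\tau^{-2}\right)\mu(R').
\end{equation}

We now check that the remaining lines satisfy the assumptions of Lemma~\ref{lem:local}. Let $Q\in\calT'\setminus\partial_{D'}\calT'$ not be spoiled, and normalize $r_Q=1$. If $D'$ is large, then $r_{R'}\geq A$. Let $l\in\calL(Q)\setminus(X\cup Y_{r_Q})$ have plane $P\in\calP_0$, and let $x\in l\cap B_Q$. Take orthonormal coordinates $z=(b,s)$ in $P$ in which $l$ has slope $\sigma\in[-1,1]$, and let $\nu=u(x\cdot z)\,dz$. Then $\sigma$ is $H$-light and $|a_\psi(\sigma)|\leq\tau$ for $\psi\in\calF$. We claim that
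\begin{equation}\label{e:bands}
\card\{i\in J_A(\sigma):2^i\geq A\}\leq CN,
\end{equation}
where $C$ does not depend on $A$.

For each such $i$ there is $y\in R'$ within distance $2A$ of $l$ such that $d(x,y)$ is comparable to $2^i$. Here and below we ignore boundedly many $i$ with $2^i\lesssim A$. Let $Q_i$ be the smallest cube of $\calT'$ that contains $y$ and has side at least $A$. It has side $A$ or is a leaf, and $l$ meets $B_{Q_i}$.

Suppose that $r_{Q_i}\geq2^i/(10C_0)$. Then $Q_i$ is a leaf, and the ancestor of $Q$ with side in $(2^i/(40C_0),2^i/(20C_0)]$ has a $D$-neighbor that is a strict descendant of $Q_i$. Since $Q$ is not spoiled, this happens for at most $N$ values of $i$.

Among the other values of $i$, each cube occurs as $Q_i$ boundedly many times. At most $N$ of these cubes are leaves, and at most $N$ have side $A$ and are grazed by $l$. For the remaining ones the balls $B(p_{Q_i},3KA)$ have bounded overlap and lie within distance $4KA$ of $l$, and each carries mass at least $c_1A$ in the slice. As $l$ is light, there are $\lesssim1$ of them. This proves~\eqref{e:bands}.

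We now fix $\tau$, $L$ and $A$ by applying Lemma~\ref{lem:local} with $H$, $CN$, $\eta$ and $\calF$, taking $A$ large compared with $C_0$ and $H/\eta$.

\subsubsection*{Step 4: exposed cubes are detected}
We claim that if $Q\in\calT'\setminus\partial_{D'}\calT'$ is exposed and not spoiled, then
\begin{equation}\label{e:detect}
\Lambda\big((\calL(Q)\setminus X)\cap Y_{r_Q}\big)\geq\eta\mu(Q).
\end{equation}
Suppose not, and normalize $r_Q=1$, $p_Q=0$. Let $Q$ be $(A_0,\xi)$-exposed with $\xi$ as in~\eqref{e:xi}, and let $\zeta$, $\alpha$, $\calP_\xi$ and $I_P$ be given by Lemma~\ref{lem:directions}. In each $P\in\calP_\xi\subset\calP_0$ use orthonormal coordinates $z=(b,s)$ such that $\langle\xi,z\rangle=|\xi_P|\,b$. The arc $I_P$ consists of the slopes $|\sigma|\leq\tan\alpha$. We will construct a measure that contradicts Lemma~\ref{lem:edge}.

Consider the marked lines of $\calL(Q)\setminus(X\cup Y_{r_Q})$ with $P\in\calP_\xi$ and direction in $I_P$. Each contains a unique point $x$ such that $v(x)$ is orthogonal to the $s$-axis, and $x\in B_Q$. In a given slice these points lie on a segment, and $\Lambda$ is comparable to $d\sigma\,dx\,d\Pi\,dP$. By Step~3 we can apply Lemma~\ref{lem:local} for each $x$. We average its conclusion over the first $\lceil L/\eta\rceil$ dyadic numbers $S\geq8A$. This gives one of them, $S$, such that~\eqref{e:local} holds at the radius $S$ for all our lines except a set of measure $\lesssim\eta$.

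Let $\chi$ be smooth on $P$, with values in $[0,1]$, equal to $1$ for $|z|\leq S$ and to $0$ for $|z|\geq2S$. If a line with slope $\sigma$ satisfies~\eqref{e:local} at the radius $S$, then~\eqref{e:tails} shows that for every point $y\in Q$ on this line
\begin{equation}\label{e:cutoff}
\left|\int_Pu(y\cdot z)\chi(z)\psi(b-\sigma s)\,dz\right|\lesssim\eta,\qquad\psi\in\calF.
\end{equation}

Let $U$ be the union of the cubes with side $1$ within distance $10S$ of $Q$. If $D'$ is large, they belong to $\calT'$ together with their descendants down to side $\rho'\leq\rho$. We have $u=u_U$ on $B(0,5S)$. Let $\tilde u$ be the sum of the $\phi_{Q'}$ over the cubes $Q'\subset U$ with side $\rho$. By Lemma~\ref{lem:smoothing}, if $\rho$ is small, all our lines except a set of measure $\eta$ have a slice that satisfies
\begin{equation}\label{e:stable}
\|u_U-\tilde u\|_{H^{-2}(\Pi)}\leq\rho^{1/16}.
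\end{equation}
Call \emph{admissible} those of our lines that satisfy~\eqref{e:cutoff} and~\eqref{e:stable}.

Let $Q'$ run over the subcubes of $Q$ with side $\rho'$. Define $g_{Q'}$ like $F_{Q'}$, but counting only the admissible lines of $\calL(Q')$. The sets $\calL(Q')\setminus X$ are disjoint subsets of $\calL(Q)$. Since $Q$ is not spoiled, \eqref{e:detect} fails and $\calT$ is stable, we get
\[
\int_{\calP_\xi}\int_{I_P}\sum_{Q'}\mu(Q')\,|F_R-g_{Q'}|\,d\theta\,dP\lesssim\eta.
\]
Fix $P\in\calP_\xi$ for which the inner integral is $\lesssim\eta$. If $\eta$ is small in terms of $\kappa$, the cubes $Q'$ such that
\begin{equation}\label{e:goodcube}
|\{\theta\in\Theta\cap I_P:g_{Q'}(\theta,P)<\delta/2\}|\leq\delta\epsilon|I_P|/100
\end{equation}
carry at least half of the measure of $Q$. We require $2^{-\Phi(\kappa)}$ to be small compared with $\epsilon\kappa$. Then $\Theta$ has density at least $\delta/4$ in $I_P$. So the admissible lines with plane $P$ through these cubes have measure at least $c'\delta^2|I_P|$, where $c'$ does not depend on $\kappa$.

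On the other hand, by~\eqref{e:bump}, every line that meets $Q$ satisfies $\int_lu_Q\gtrsim1$. So those with direction in $I_P$ whose slice satisfies $\int_\Pi u_Q<c$ have measure at most $C'c|I_P|$, where $C'$ does not depend on $\kappa$. We fix $c<c'\delta^2/C'$. Then some cube $Q'$ satisfies~\eqref{e:goodcube} and meets an admissible line whose slice satisfies
\begin{equation}\label{e:mass}
\int_\Pi u_Q\geq c.
\end{equation}
Let $G$ be the union of the arcs of generation $j$ contained in $I_P$ that contain the direction of an admissible line through $Q'$. By~\eqref{e:goodcube} and Lemma~\ref{lem:directions}~$(ii)$, $G$ covers all of $I_P$ but a proportion $\epsilon_\zeta/10$.

Fix $x\in Q'$ and set $\nu=\chi(z)\tilde u(x\cdot z)\,dz$. Suppose that an admissible line with plane $P$ and slope $\sigma$ passes through $y\in Q'$, and let $\sigma'$ lie in the same arc of generation $j$ as $\sigma$. By~\eqref{e:stable} and the smoothness of $\tilde u$, for every $h\in C^2(\R)$,
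\begin{multline}\label{e:transfer}
\left|\int_Pu(y\cdot z)\chi(z)h(b-\sigma s)\,dz-\int h(b-\sigma's)\,d\nu\right|\\
\leq\big(C(S)\rho^{1/16}+C(S,\rho)(\rho'+2^{-j})\big)\|h\|_{C^2}.
\end{multline}
We choose $\rho$, and then $\rho'$ and $\Phi(\kappa)$, so that the factor in brackets is much smaller than $\eta$ and $c$. Then $\nu$ has the following properties.

First, every slope in $G$ is $3H$-light for $\nu$, and satisfies $|a_\psi|\lesssim\eta$, hence $|a_\psi|\leq\epsilon$, for all $\psi\in\calF$. This follows from~\eqref{e:transfer}, the lightness of admissible lines and~\eqref{e:cutoff}.

Second, $\nu([-10C_0,10C_0]^2)\geq c/2$. This follows from~\eqref{e:mass} and the same comparison, applied to a bump function equal to $1$ for $|z|\leq4C_0$.

Third, let $z$ be in the support of $\nu$ with $|z|\leq2/(\epsilon\kappa)$. Then $x\cdot z$ is within distance $1$ of a point of $E\cap B(0,A_0)$. Since $Q$ is $(A_0,\xi)$-exposed we get $\langle\xi,z\rangle\leq2C_0$, so $b\leq2C_0/\zeta$.

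The image of $\nu$ under $(b,s)\mapsto(b,s\tan\alpha)$ thus has the three properties excluded by Lemma~\ref{lem:edge}. This contradiction proves~\eqref{e:detect}.

\subsubsection*{Step 5: absorption}
For fixed $r$, the sets $\calL(Q)\setminus X$ with $Q\in\calT'$ and $r_Q=r$ are disjoint. We sum~\eqref{e:detect} and use~\eqref{e:Y}, \eqref{e:spoiled} and~\eqref{e:boundary}:
\[
\frac1{\mu(R')}\sum_{Q\in\calT'\text{ exposed}}\mu(Q)\leq\frac M4+C(D')+\frac C\eta\left(\frac{1+M}N+\tau^{-2}\right).
\]
We may assume that $N\geq4C/\eta$. Taking the maximum over $R'$ gives $M\leq M/2+C''$. Since $M$ is finite, $M\leq2C''$. This completes the proof of Proposition~\ref{prop:main}.\qed

\section{Large Favard measure implies BPiLG}\label{sect:end}

\begin{theorem}\label{thm:wgl}
Let $k\geq2$ and let $E\subset\Hek$ be an Ahlfors regular set such that $\Fav(E\cap B(p,r))\geq\delta_0r^{2k+1}$ for all $p\in E$, $r>0$. Then $E$ satisfies the WGL, with constants depending only on $k$, $\delta_0$ and the regularity constant of $E$.
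\end{theorem}

\begin{proof}
Fix $\epsilon>0$ and call a cube $Q$ \emph{bad} if $\beta_E(p_Q,C_0r_Q)>\epsilon$. It suffices to show that the bad subcubes of any cube $R_0$ have total measure at most $C(\epsilon)\mu(R_0)$. Since $r_*$ is arbitrary, Lemma~\ref{lem:trees} reduces this to the same bound for the bad cubes of an $\epsilon_*$-stable tree $\calT$, in terms of its top $R$. Let $f$, $K\geq C_0$ and $\calO$ be given by Proposition~\ref{prop:main}.

Call $Q\in\calT$ \emph{steep} if there are $x\in Q$ and $y\in E$ with
\[
10Kr_Q\leq d(x,y)\leq20Kr_Q\qquad\text{and}\qquad\dist(y,x\cdot\LL_f)\leq r_Q.
\]
We claim that
\begin{equation}\label{e:steep}
\sum_{Q\text{ steep}}\mu(Q)\lesssim\mu(R).
\end{equation}
For each line $l$ with direction $f$, form a set $Z(l)\subset l$ by choosing a point in $l\cap B_O$ for every $O\in\calO$ such that this intersection is nonempty. Then $\int\card Z(l)\,dl\lesssim\mu(R)$.

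By~\eqref{e:boundary} we need only consider steep cubes $Q\notin\partial_{20K}\calT$. The cube $Q'\ni y$ with side $r_Q$ then belongs to $\calT$. The lines with direction $f$ through a ball $B(x,c(K)r_Q)$ meet both $B_Q$ and $B_{Q'}$, and they have measure $\gtrsim\mu(Q)$. By Proposition~\ref{prop:main}, for each of them $Z(l)$ contains two points of $B(p_Q,30Kr_Q)$ at distance at least $r_Q$ from each other.

For a given line, at most $C\card Z(l)$ cubes $Q$ have this last property. To see this, take nested maximal $2^i$-separated subsets $Z_i\supset Z_{i+1}$ of $Z(l)$. For each such $Q$, the ball $B(p_Q,31Kr_Q)$ contains at least two points of $Z_i$ when $2^i=r_Q/4$, and at most one when $2^i\geq62Kr_Q$. So it contains a point of $Z_i\setminus Z_{i+1}$ with $2^i$ comparable to $r_Q$. Each point of $Z(l)$ is obtained in this way from boundedly many cubes. Integrating over $l$ proves~\eqref{e:steep}.

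Cut $\calT$ into trees by declaring each steep cube to be a leaf and starting again from its children in $\calT$. By~\eqref{e:steep} their tops have total measure $\lesssim\mu(R)$. Let $\calS$ be one of these trees and let $T$ be its top. For $x\in T$ let $r(x)$ be the side of the leaf of $\calS$ that contains $x$.

Let $x,y\in T$ satisfy $d(x,y)\geq40Kr(x)$. There is a cube $Q\in\calS$ containing $x$, which is not a leaf, such that $10Kr_Q\leq d(x,y)\leq20Kr_Q$. It is not steep, so
\[
\dist(x^{-1}\cdot y,\LL_f)>\|x^{-1}\cdot y\|/(20K).
\]
The cones $C_\lambda(f)$ shrink to $\LL_f\setminus\{0\}$ as $\lambda\to1$, and they are invariant under inversion. So there is $\lambda=\lambda(K)$ such that neither $x^{-1}\cdot y$ nor $y^{-1}\cdot x$ belongs to $C_\lambda(f)$.

Take a maximal subset of $T$ whose distinct points satisfy $d(x,y)\geq40K\min(r(x),r(y))$. By Theorem~\ref{thm:known}~$(a)$ it lies on an intrinsic $(\lambda,f)$-Lipschitz graph $\Gamma$. By maximality, $\dist(x,\Gamma)\leq40Kr(x)$ for all $x\in T$.

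Let $D$ be a power of two that is large compared with $K/\epsilon$, and let $Q\in\calS\setminus\partial_D\calS$. Every $x\in E\cap B_Q$ belongs to $T$ and satisfies $r(x)\leq r_Q/D$. So if $Q$ is bad, then $\beta_\Gamma(q,s)>\epsilon/8$ for all $q\in\Gamma\cap B_Q$ and $s\in[3C_0r_Q,4C_0r_Q]$, and $\calH^m(\Gamma\cap B_Q)\gtrsim\mu(Q)$. By Theorem~\ref{thm:known}~$(b)$ and~\eqref{e:boundary}, the bad cubes of $\calS$ have total measure at most $C(\epsilon)\mu(T)$. Summing over $\calS$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly $(ii)$ implies $(iii)$. Condition $(iii)$ gives a big projection in each ball, and it gives the WGL by Theorem~\ref{thm:wgl}. So it implies $(i)$ by Theorem~\ref{thm:known}~$(c)$, and $(i)$ implies the BWGL by Theorem~\ref{thm:known}~$(b)$.

It remains to recall why $(i)$ implies $(ii)$, compare~\cite{CFO}. Let $\Gamma$ be an intrinsic $(\lambda,\theta_0)$-Lipschitz graph and set $\lambda'=(1+\lambda)/2$. If $|\theta-\theta_0|\leq(1-\lambda)/2$, then $C_{\lambda'}(\theta)\subset C_\lambda(\theta_0)$, so $\Gamma$ lies on an intrinsic $(\lambda',\theta)$-Lipschitz graph $\Gamma'$. For $p\in\Gamma'$ the cone condition gives $\pi_\theta(B(p,c(\lambda)r))\subset\pi_\theta(\Gamma'\cap B(p,r))$. Thus the measure $A\mapsto\calH^m(\pi_\theta(A))$ on $\Gamma'$ gives mass $\gtrsim r^m$ to the balls of radius $r$ centered on $\Gamma'$. It therefore dominates a multiple of $\calH^m$ on $\Gamma'$, and we apply this to $A=E\cap\Gamma\cap B(p,r)$.
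\end{proof}

\begin{remark}
The assumption $k\geq2$ is used three times: for the existence of horizontal $2$-planes, for the decay $|\tau|^{-k}$ in Lemma~\ref{lem:smoothing}, and in Lemma~\ref{lem:full}, where the group $\theta^\omega\times\R$ must be non-abelian.
\end{remark}

\end{document}
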